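\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper,top=32mm,bottom=32mm,left=25mm,right=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\title[Matrix integrals and the torus threshold]{When Is a Matrix Integral Given by Its Diagrams? Genus Expansions, Smooth Statistics, and the Torus Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
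\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Num}{\mathcal{N}}
\newcommand{\Was}{\mathcal{W}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\begin{abstract}
We study integrals of $e^{N\Tr W}$ over independent GUE matrices, where $W$ is a self-adjoint non-commutative polynomial. Suppose that the series counting the diagrams of $W$ on the sphere and on the torus converge absolutely with radius larger than one. We prove that the integral, restricted by one polynomial norm inequality, has the genus expansion to all orders. Neither small coupling nor convexity is assumed. For non-negative coefficients the threshold is exact: beyond it no such restricted model converges strongly to the planar solution, even when the planar series still converges. As applications, we obtain expansions of smooth multi-trace statistics, the decay of their cumulants, and a Central Limit Theorem in the whole subcritical range.
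\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Expanding a matrix integral in its coupling constants produces a sum over maps, in which a map of genus $g$ carries the factor $N^{2-2g}$ \cite{tH,BIPZ}. Integrals over several matrices produce maps with colored edges, and so describe spin systems on random surfaces. This correspondence is an identity between formal series \cite{Eyn}. A basic problem is to decide for which couplings it gives the behavior of an actual integral as $N\to\infty$.

For one matrix, the joint law of the eigenvalues is explicit and the expansion is well understood \cite{EM,BG}. For general potentials in several matrices, it was proved at small coupling by Guionnet and Maurel-Segala \cite{GMS06,GMS07,MS}, with a norm cut-off when the integral diverges, and by a different method by Parraud and Schnelli \cite{PS}. Under convexity assumptions, Guionnet and Shlyakhtenko obtained the leading order and strong convergence \cite{GS09}. Jekel, Nikitopoulos and Parraud \cite{JNP} recently treated smooth convex potentials, under a bound on the Hessian that depends on the order of the expansion. Certain low temperature models are studied in \cite{GMS22}. Collins and Nagatsu \cite{CN} extended the polynomial method of \cite{CGTV,CGV} to smooth multi-trace statistics. They proposed smooth regularization as a way to interpret divergent models, and proved that each Taylor coefficient of the regularized free energy has a limit. Their result concerns the formal series only.

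The models that count maps with positive weights are typically neither convex nor confining, and the interesting couplings are those near the singularity of the series. The methods above do not reach this range. We consider
\[
Z_N(W,P)=\int_{\|P(X)\|\le 1}e^{N\Tr W(X)}\,d\gamma_N(X),
\]
where $\gamma_N$ is the law of $d$ independent GUE matrices and $P$ is a polynomial that does not depend on $N$. Let $F_g(W)$ be the generating series of maps of genus $g$, and let $\rho_g$ be the radius of convergence of $F_g(z|W|)$, where $|W|$ is obtained by taking absolute values of the coefficients. We show that the number $\min(\rho_0,\rho_1)$ governs the problem:
\begin{enumerate}
\item If $0\le z<\min(\rho_0,\rho_1)$, then for every sufficiently fine cut-off $P$,
\[
\log Z_N(zW,P)\sim\sum_{g\ge0}N^{2-2g}F_g(zW),
\]
with a remainder bound at every order. The Gibbs measure converges strongly to the planar solution (Theorem \ref{thm:main}).
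\item If $W$ has non-negative coefficients and $z>\min(\rho_0,\rho_1)$, then this strong convergence fails for every cut-off (Theorem \ref{thm:converse}).
\end{enumerate}
It can happen that $\rho_1<\rho_0$. The validity of the planar approximation is then decided by the diagrams of genus one. This parallels the relation between torus divergences and tachyons in string theory \cite{KS}.

The proof of (1) has three parts. We cut a map of any genus into discs and annuli along few edges, and bound these by reflection. We then use these bounds to solve the Langevin equation by a tree expansion, and to show that it contracts after a long time. Finally, an entropy argument identifies the solution with the restricted Gibbs measure. The tree expansion is due to Parisi and Wu \cite{PW}, and the use of Langevin dynamics for matrix models follows \cite{BS,GS09}. The proof of (2) combines a second variation with a peeling exploration.

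We give three applications:
\begin{enumerate}
\item The smooth multi-trace expansion of \cite{CN} holds for every subcritical model.
\item So do the decay of higher cumulants and the Central Limit Theorem.
\item For the Ising and Potts models on trivalent maps, a smoothly regularized integral has the genus expansion up to the planar critical point.
\end{enumerate}
We do not treat the threshold itself, and the cut-off is obtained by a compactness argument. For coefficients of both signs, our condition is only sufficient.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes the notation and lists the results that we quote. Section \ref{sec:maps} bounds maps of all genera and constructs the planar solution. Section \ref{sec:dyn} concerns the Langevin equation. The expansion and its converse are proved in Section \ref{sec:main}, and Section \ref{sec:app} contains the applications.

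\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and combinatorial preliminaries}
We fix $d\ge2$ and $D\ge2$. (A model with one matrix is included by adding an unused variable.) For a $d$-tuple of matrices we write $\|X\|=\max_i\|X_i\|$ and $|X|^2=\sum_i\Tr X_i^*X_i$, and we set $\tr=N^{-1}\Tr$. The Hermitian tuples form a Euclidean space $\mathcal H_N$, on which $\gamma_N$ has density proportional to $e^{-N|X|^2/2}$. Constants $C,c>0$ do not depend on $N$ and can change between occurrences. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-cN}$ for large $N$.

For a word $w$ in self-adjoint variables $X_1,\dots,X_d$, put
\[
\partial_iw=\sum_{w=aX_ib}a\otimes b,\qquad \D_iw=\sum_{w=aX_ib}ba,\qquad \Num w=|w|\,w .
\]
A \emph{potential} is a polynomial
\[
W=\sum_{1\le|w|\le D}\frac{c_w}{|w|}\,w,
\]
where $c_w$ is invariant under rotation of $w$ and $c_{w^*}=\overline{c_w}$. Up to a constant, every self-adjoint polynomial of degree at most $D$ has the same trace as a potential. We have $\D_iW=\sum_uc_{X_iu}u$. The potential with coefficients $|c_w|$ is denoted by $|W|$.

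A \emph{map} is a connected orientable ribbon graph with at least one edge, whose edges are colored by $1,\dots,d$. It is \emph{rooted} if a half-edge is distinguished. The colors around a vertex spell a word $w$ up to rotation, and the vertex has weight $c_w$. The weight $c(M)$ of a map is the product of its vertex weights, and
\[
F_g(W)=\sum_{M\text{ rooted, of genus }g}\frac{c(M)}{2\,\#\{\text{edges of }M\}} .
\]

We also use maps in which some vertices are declared \emph{outer}. These have weight $1$ and arbitrary degree. The others are \emph{inner}, and we may assume that they have degree at most $D$. For non-empty words $q_1,\dots,q_r$, let $\M^W_g(q_1,\dots,q_r)$ be the total weight of the maps of genus $g$ with $r$ labelled outer vertices, the $j$-th of which spells $q_j$ from a marked half-edge. We set $\tau_W(q)=\M_0^W(q)$ and $\tau_W(1)=1$, and extend these definitions by linearity.

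\begin{definition}
A potential $W$ is \emph{subcritical} if $F_0(\lambda|W|)+F_1(\lambda|W|)<\infty$ for some $\lambda>1$.
\end{definition}

\subsection{Strong convergence and cut-offs}
All $C^*$-probability spaces carry a faithful trace $\tau$. Matrix tuples $X^N$ \emph{converge strongly} to $x$ if $\tr Q(X^N)\to\tau(Q(x))$ and $\|Q(X^N)\|\to\|Q(x)\|$ for every polynomial $Q$.

\begin{theorem}[\cite{HT,Male}]\label{thm:male}
Let deterministic tuples $X^N$ converge strongly to $x$, and let $G^N$ be a finite family of independent GUE matrices. Then $(X^N,G^N)$ almost surely converges strongly to $(x,\mathbf s)$, where $\mathbf s$ is a free semicircular family that is free from $x$.
\end{theorem}

We use two facts about a free semicircular family $\mathbf s=(s_1,\dots,s_d)$. The algebra $C^*(\mathbf s)$ has a unique tracial state \cite{Av}. A polynomial of degree $n$ satisfies $\|Q(\mathbf s)\|\le(n+1)^{3/2}\|Q(\mathbf s)\|_{L^2(\tau)}$ \cite{Boz}.

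\begin{definition}
A \emph{planar solution} of $W$ is a self-adjoint tuple $x$ in a $C^*$-probability space such that $\tau(q(x))=\tau_W(q)$ for all $q$, the series being absolutely convergent. A \emph{cut-off} for $x$ is a polynomial $P$ with $\|P(x)\|<1$ such that the sets
\[
\Omega_P^N=\{X\in\mathcal H_N:\|P(X)\|\le1\}
\]
are bounded in operator norm, uniformly in $N$. We write
\[
Z_N(W,P)=\int_{\Omega_P^N}e^{N\Tr W}d\gamma_N,\qquad d\mu_N^{W,P}=Z_N(W,P)^{-1}1_{\Omega_P^N}\,e^{N\Tr W}d\gamma_N .
\]
\end{definition}

A cut-off $P'$ is \emph{finer} than $P$ if $\Omega_{P'}^N\subset\Omega_P^N$ for all $N$. A statement holds for \emph{sufficiently fine} cut-offs if it holds for all those finer than a fixed one. If finitely many polynomials satisfy $\|Q_j(x)\|<1$ and $R>\|x\|$, then for large $k$
\begin{equation}\label{eq:cutoff}
P=\sum_j(Q_j^*Q_j)^k+\sum_i(X_i/R)^{2k}
\end{equation}
is a cut-off which forces $\|Q_j(X)\|\le1$ and $\|X\|\le R$.

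\subsection{Technical preliminary results}

\begin{lemma}\label{lem:count}
There are at most $72^ss^{2g}$ uncolored rooted maps with $s$ edges and genus $g$.
\end{lemma}

\begin{proof}
The number $\varepsilon_g(s)$ of such maps with one vertex satisfies $\varepsilon_g(s)\le4\varepsilon_g(s-1)+4s^2\varepsilon_{g-1}(s-2)$ by the Harer--Zagier recursion \cite{HZ}. Hence $\varepsilon_g(s)\le8^ss^{2g}$. A general map is determined by the contour word of a spanning tree, which has $2s$ letters of three kinds, and by the map obtained by contracting this tree.
\end{proof}

\begin{lemma}[Separators]\label{lem:sep}
Let $r\ge2$. A graph with $n$ vertices, degrees at most $D$ and genus at most $g$ can be divided into components with at most $r$ vertices by removing $C_D(n/\sqrt r+g\sqrt r)$ edges.
\end{lemma}

\begin{proof}
Removing $O(\sqrt{Dgn})$ edges makes the underlying simple graph planar \cite{DV}. A planar graph falls into components with at most $r$ vertices after $O(n/\sqrt r)$ vertices are removed \cite[Theorem 2]{LT}.
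\end{proof}

We write $\Was$ for the quadratic Wasserstein distance on $(\mathcal H_N,|\cdot|)$.

\begin{lemma}[Gradient flow inequalities]\label{lem:flow}
Let $V$ be smooth on $\mathcal H_N$ with $\|\nabla^2V\|\le\Lambda$, and let $\pi\propto e^{-NV}$ be a probability measure with a second moment. Let $S_t$ be the semigroup of $dX=-\nabla V\,dt+\sqrt{2/N}\,dB$, acting on measures, and let $\F=N^{-1}\Ent(\cdot\,|\pi)$. For probability measures $\alpha,\beta$ with second moments and $\F(\alpha)<\infty$,
\begin{align}
\Was(\alpha,S_T\alpha)^2&\le T\big(\F(\alpha)-\F(S_T\alpha)\big),\label{eq:diss}\\
\F(S_1\beta)&\le\F(\alpha)+C_\Lambda\Was(\alpha,\beta)^2,\label{eq:reg}
\end{align}
where $C_\Lambda$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
By \cite[Theorems 11.2.1 and 11.2.8]{AGS}, $S_t$ is the gradient flow of the $(-\Lambda)$-convex functional $\F$. The energy identity and the Cauchy--Schwarz inequality give \eqref{eq:diss}. The evolution variational inequality reads
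\[
\tfrac12\tfrac{d}{dt}\big(e^{-\Lambda t}\Was(S_t\beta,\alpha)^2\big)\le e^{-\Lambda t}\big(\F(\alpha)-\F(S_t\beta)\big).
\]
Since $\F(S_t\beta)$ decreases, integration over $[0,1]$ gives \eqref{eq:reg}.
\end{proof}

The last lemma combines Proposition 3.1 and Lemma 2.1 of \cite{CGV}.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $A\ge24$ and let $f$ be an even real polynomial of degree at most $2k$ with $|f(1/N)|\le2$ for all integers $N\ge Ak$. Then $|f^{(j)}(u)|\le C(CAk^2)^j$ for $|u|\le1/(4Ak)$ and $j\ge0$, with $C$ universal.
\end{lemma}

\section{Maps of all genera and the planar solution}\label{sec:maps}

\subsection{Reduction to discs and annuli}
In this subsection all weights are taken in absolute value.

A \emph{piece} is a connected ribbon graph of genus $0$ with inner vertices only, which also has at least one unpaired colored half-edge, or \emph{leg}. A face containing a leg is a \emph{hole}. A piece with one hole is a \emph{disc}, and a piece with two holes is an \emph{annulus}. To \emph{cut} an edge is to replace it by two legs.

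\begin{lemma}\label{lem:cut}
For every $\delta>0$ there is $C_\delta$ such that a piece with $h$ holes and $n\le r$ vertices, where $r\ge2$, can be divided into discs and annuli by cutting at most $\delta n+C_\delta(h-2)_+\log r$ edges.
\end{lemma}

\begin{proof}
We use induction on the number of edges, and may assume $h\ge3$. Let $H$ be the plane dual graph. The holes are vertices of $H$, and the vertices of the piece are faces of $H$, of degree at most $D$. Fix a hole $b$, and let $H_j$ be the subgraph induced on the ball of radius $j$ around $b$. Choose a multiple $J=O_\delta(\log r)$ of $D$ with $(1+\delta/D)^{J/D-1}>r$.

Suppose first that $H_J$ contains another hole. Cut along a shortest path from $b$ to a nearest one. This costs at most $J$ edges and leaves one piece with $h-1$ holes.

Otherwise, suppose that two holes lie in different faces of $H_J$. Some cycle of $H_J$ separates them. Separation is additive modulo $2$, so a fundamental cycle of a breadth-first tree rooted at $b$ separates them too. Cut along this cycle and along the tree path joining it to $b$. This costs at most $2J+1$ edges and leaves two pieces, with $h_1,h_2\ge2$ holes and $h_1+h_2=h+1$. In both cases the sum of the numbers $h-2$ drops by one.

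It remains to treat the case where all holes other than $b$ lie in one face of $H_J$. They then lie in one face of $H_j$ for each $j\le J$. Let $U_j$ be the set of vertices of the piece in that face. These sets are connected and decreasing. A face of $H$ whose boundary lies in $H_j$ is not in $U_j$. For $j\ge D$ we can therefore let $A_j$ be the component of the complement of $U_j$ that contains all vertices incident to $b$. Let $E_j$ be the set of edges leaving $A_j$. Both $A_j$ and its complement are connected, so $E_j$ is dual to a simple cycle of $H_j$, which separates $b$ from the other holes. Cutting $E_j$ leaves an annulus with vertex set $A_j$ and a piece with $h$ holes.

Every endpoint of an edge of $E_j$ belongs to $A_{j+D}$, so $|A_{j+D}|\ge|A_j|+|E_j|/D$. By the choice of $J$, some $j$ has $|E_j|\le\delta|A_j|$. We cut this set and apply the induction hypothesis to the remaining $n-|A_j|$ vertices.
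\end{proof}

Discs and annuli can be bounded by gluing them to their mirror images. Fix $n$ and non-empty words $u,v$, and put $k=|u|+|v|$. Consider the annuli with $n$ vertices whose holes spell $u$ and $v$ from two marked legs, or else the discs with $n$ vertices whose hole spells $uv$ from a marked leg. Let $\mathfrak a$ be the total weight of the chosen family.

Take $2p$ members of the family, reflect every second one, and glue consecutive ones alternately along $v$ and along $u$. Reflection preserves weights because $|c_{w^*}|=|c_w|$. We close this \emph{chain} in one of two ways. We may glue its ends together, which gives a torus for annuli and a sphere for discs. For annuli we may instead attach an outer vertex to each end, which gives a sphere. The result is rooted at the first marked leg.

\begin{lemma}\label{lem:chain}
Suppose that the distinct closed chains have total weight $O(\beta^{2pn})$ as $p\to\infty$. Then $\mathfrak a\le C_\delta^k((1+\delta)\beta)^n$ for every $\delta>0$, where $C_\delta$ depends only on $\delta$ and $D$.
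\end{lemma}

\begin{proof}
A closed chain has at most $pnD+k$ edges, of which at most $pk+k$ come from gluing. The $2p$ members are recovered from the set of glued edges and one marked leg in each member. For $\epsilon\in(0,1)$, each closed chain therefore arises at most $k^{2p}(1+\epsilon)^{pnD+k}\epsilon^{-pk-k}$ times. Taking $2p$-th roots gives $\mathfrak a\le k\epsilon^{-k/2}(1+\epsilon)^{nD/2}\beta^n$.
\end{proof}

For $\ell\ge1$, let $A(n,\ell,g)$ be the total weight of the maps of genus $g$ with $n$ inner vertices and with outer vertices of total degree $\ell$, rooted at a half-edge of an outer vertex.

\begin{proposition}\label{prop:allgenus}
The following are equivalent.
\begin{enumerate}
\item[(a)] $W$ is subcritical.
\item[(b)] For some $\lambda>1$ and $C$, the discs and annuli with $n$ vertices and $k$ legs, rooted at a leg, have total weight at most $C^k\lambda^{-n}$.
\item[(c)] For some $\theta<1$ and $C$, we have $A(n,\ell,g)\le C^{\ell+g}\theta^n(n+\ell)^{2g}$ for all $n,\ell,g$.
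\end{enumerate}
\end{proposition}

\begin{proof}
Under (a), the rooted spheres and tori with $n$ vertices have total weight $O(\beta^n)$ for some $\beta<1$. We apply Lemma \ref{lem:chain} and sum over the at most $kd^k$ pairs $(u,v)$. A disc with one leg is handled by gluing it to a single reflected disc. This proves (b). Condition (c) implies (a), by placing an outer vertex of degree two on the root edge.

Assume (b). After decreasing $\lambda>1$, we can choose $\epsilon\in(0,1)$ such that
\begin{equation}\label{eq:pieces}
\sum|c(\Pi)|\,\lambda^{n(\Pi)}\epsilon^{k(\Pi)}\le1,
\end{equation}
the sum being over all rooted discs and annuli $\Pi$.

Let $M$ be counted by $A(n,\ell,g)$. Cut all edges at outer vertices and apply Lemma \ref{lem:sep}. At most $g$ of the resulting components have positive genus, and we cut all their edges. So far we have cut $s_1\le Cn/\sqrt r+C_rg+\ell$ edges, and the pieces have at most $2s_1$ holes in total. Lemma \ref{lem:cut} turns them into discs and annuli with at most $\delta n+2C_\delta s_1\log r$ more cuts. For $r$ large, the total number of cut edges is
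\[
s\le2\delta n+C_\delta'(g+\ell).
\]

Root each piece at a leg and choose a spanning tree by a rule that depends only on the rooted piece. In $M$, contract these trees and delete the other edges of the pieces. We obtain a rooted map $M'$ with $s$ edges and genus at most $g$. The map $M$ is determined by $M'$, by the set of its half-edges that are roots of pieces, and by the rooted pieces themselves. Lemma \ref{lem:count} and \eqref{eq:pieces} give
\[
A(n,\ell,g)\le\lambda^{-n}\sum_s(g+1)\,(288d/\epsilon^2)^s\,s^{2g}.
\]
Here $s$ obeys the bound above and $s\le Dn+\ell$. Choosing $\delta$ with $(288d/\epsilon^2)^{2\delta}<\lambda$ proves (c).
\end{proof}

In particular, for subcritical $W$ there is $c_0>0$ such that
\begin{equation}\label{eq:sumg}
\sum_{g\ge0}N^{-2g}A(n,\ell,g)\le2C^\ell\theta^n\qquad\text{whenever }n+\ell\le c_0N .
\end{equation}

\subsection{The planar solution}
We work with polynomials modulo constants and commutators, a space on which $\D_i$ is defined and $\Num$ is invertible. Put
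\[
Ku=\sum_i\Big(\D_iu\,\D_iW+(\tau_W\otimes\mathrm{id}+\mathrm{id}\otimes\tau_W)\,\partial_i\D_iu\Big).
\]
This operator commutes with the involution. It appears in the second order Schwinger--Dyson equation \cite{GMS07}:
\begin{equation}\label{eq:tutte}
\M_0^W(\Num u,q)=\M_0^W(Ku,q)+\sum_i\tau_W(\D_iu\,\D_iq).
\end{equation}
We recall the combinatorial proof, which we shall need again. In a planar map with outer vertices $u$ and $q$, choose a half-edge at $u$ and \emph{peel} it as follows. If its edge leads to an inner vertex, contract the edge, so that this vertex is absorbed into $u$. If the edge is a loop, delete it together with the side that does not contain $q$. If the edge leads to $q$, contract it and stop. These cases give the three terms on the right of \eqref{eq:tutte}.

At small coupling, the isomorphism in the next statement is due to Guionnet and Shlyakhtenko \cite{GS14}.

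\begin{proposition}\label{prop:planar}
If $F_0(\lambda|W|)<\infty$ for some $\lambda>1$, then $W$ has a planar solution $x$, and $C^*(1,x)\cong C^*(\mathbf s)$. In particular, $C^*(1,x)$ has a unique tracial state.
\end{proposition}

\begin{proof}
Let $K_z$ be the operator attached to $zW$, and set
\[
v_z=\D\,\Num^{-1}\sum_{j\ge0}(K_z\Num^{-1})^jW=\sum_{n\ge0}z^nv_n .
\]
Since $K_0$ lowers the degree, each $v_n$ is a tuple of self-adjoint polynomials, of degree at most $1+(n+1)(D-2)$. Iterating \eqref{eq:tutte} gives the formal identity
\begin{equation}\label{eq:tauz}
\partial_z\tau_{zW}(q)=\M_0^{zW}(W,q)=\sum_i\tau_{zW}(v_{z,i}\,\D_iq).
\end{equation}
Let $\xi(z)=\sum z^n\xi_n$ be the formal solution of $\xi'=v_z(\xi)$, $\xi(0)=\mathbf s$. Then $\xi_n$ is a polynomial in $\mathbf s$ of degree at most $1+n(D-2)$. The functionals $q\mapsto\tau(q(\xi(z)))$ also satisfy \eqref{eq:tauz}, which determines its solution order by order. Thus $\tau(q(\xi(z)))=\tau_{zW}(q)$.

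Denote by a bar the same objects for $|W|$. They have non-negative coefficients, which dominate those for $W$. All words in $\mathbf s$ have non-negative trace, so coefficientwise domination implies domination of moments, and hence of norms. After decreasing $\lambda$, the hypothesis gives
\[
\lambda^{2n}\tau(\bar\xi_{n,i}^{\,2})\le\tau_{\lambda|W|}(X_i^2)<\infty .
\]
By the inequality of \cite{Boz}, $\xi$ and $\bar\xi$ are holomorphic in $|z|<\lambda$ with values in $C^*(\mathbf s)^d$. So $x=\xi(1)$ is a planar solution.

For $|z|<\lambda_1<\lambda$, domination also gives $\|z^nv_n(\xi(z))\|\le(|z|/\lambda_1)^n\|\bar\xi'(\lambda_1)\|$. The series $\xi'(z)=\sum z^nv_n(\xi(z))$ may therefore be differentiated term by term. By induction, all derivatives of $\xi$ at $1$ have entries in $C^*(1,x)$. By analytic continuation so does $\xi(0)=\mathbf s$.
\end{proof}

\section{The Langevin equation}\label{sec:dyn}

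Throughout this section, $W$ is subcritical and $z\in[0,1]$. The estimates are uniform in $z$.

\subsection{The tree expansion}
Let $(G_t)_{t\in\R}$ be the stationary solution of $dG=-G\,dt+\sqrt{2/N}\,dB$ on $\mathcal H_N$. Its covariance is that of $\gamma_N$ multiplied by $e^{-|t-s|}$. Put $\mathcal If(t)=\int_{-\infty}^te^{-(t-s)}f(s)\,ds$. We define Hermitian processes $Y^{[n]}$ by the formal equation
\[
Y(z)=\sum_{n\ge0}z^nY^{[n]}=G+z\,\mathcal I\,\D W(Y(z)).
\]
Thus $Y^{[n]}_t$ is a sum over planted plane trees with $n$ inner vertices. The root has time $t$, each inner vertex has an earlier time than its parent, and each leaf carries a coordinate of $G$ at the time of its parent. Let $\g$ be a free semicircular process with covariance $\delta_{ij}e^{-|t-s|}$, and define $y^{[n]}$ from $\g$ in the same way.

The next lemma is the diagrammatic form of stochastic quantization \cite{PW}; a general version is proved in \cite{BCG}. We derive it from first passage percolation, in line with the interpretation of Langevin time as a distance \cite{JR}.

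\begin{lemma}\label{lem:wick}
For non-empty words $q_1,\dots,q_r$,
\[
[z^n]\,\E\prod_{j=1}^r\Tr q_j(Y_t(z))=\sum_Mc(M)N^{\chi(M)-r}.
\]
The sum is over ribbon graphs with outer vertices $q_1,\dots,q_r$ and $n$ inner vertices in which every component has an outer vertex, and $\chi$ is the Euler characteristic. If the orders of the individual factors $Y^{[\cdot]}$ are restricted, each term is multiplied by a number in $[0,1]$.
\end{lemma}

\begin{proof}
Expand in trees and apply Wick's formula. The trees and the pairing form a ribbon graph $M$, with a spanning forest rooted at the outer vertices. Each face contributes $N$ and each edge outside the forest contributes $N^{-1}$, which gives $N^{\chi-r}$. Let $t-u_v$ be the time of the vertex $v$. The remaining factor is
\begin{equation}\label{eq:fpp}
\prod_{\text{edges }vv'}e^{-|u_v-u_{v'}|}\prod_{v\text{ inner}}du_v ,
\end{equation}
where $u$ vanishes at the outer vertices and increases along the forest.

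Now give the edges of $M$ independent exponential lengths of mean one. Then \eqref{eq:fpp} is the joint law of the geodesic forest and of the distances $u_v$ to the set of outer vertices. Indeed, an edge of the forest must have length $|u_v-u_{v'}|$, and every other edge must be longer than that. So \eqref{eq:fpp} has total mass one.
\end{proof}

We shall use the following consequence of the Gaussian tail bound and a net argument. For all $S,\epsilon>0$ there is $\delta>0$ such that w.o.p.
\begin{equation}\label{eq:G}
\|G_s\|\le C(1+|s|)\ \ (s\in\R),\qquad\|G_s-G_{s'}\|\le\epsilon\ \ (|s|\le S,\ |s-s'|\le\delta).
\end{equation}

\begin{lemma}\label{lem:norm}
There are $\vartheta<1$ and $C$ such that $\|y_t^{[n]}\|\le C\vartheta^n$ for all $n$. For $a>0$ small and $L=\lfloor aN\rfloor$, w.o.p.
\[
\sup_{0\le t\le1}\|Y^{[n]}_t\|\le C\vartheta^n\qquad\text{for all }n\le L .
\]
\end{lemma}

\begin{proof}
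Let $p$ be even. By Lemma \ref{lem:wick} and \eqref{eq:sumg},
\[
\E\Tr(Y^{[n]}_{i,t})^p\le2N(C\theta^n)^p\qquad\text{if }p(n+1)\le c_0N.
\]
The free Wick formula keeps only genus $0$, so $\tau((y^{[n]}_{i,t})^p)\le(C\theta^n)^p$ for all even $p$. This gives the first claim.

For $n\ge1$ we have $Y^{[n]}=\mathcal IU^{[n]}$, where $U^{[n]}$ is a sum of at most $C(n+1)^D$ products of fewer than $D$ factors $Y^{[n_j]}$ with $\sum n_j=n-1$. Choose $p$ even with $c_0N/2\le Dp(n+1)\le c_0N$. The H\"older and Minkowski inequalities give
\[
\Big\|\sup_{0\le t\le1}\|Y_t^{[n]}\|\Big\|_{L^p}\le\int_{-\infty}^1e^{s}\,\big\|\|U_s^{[n]}\|\big\|_{L^p}\,ds\le C(n+1)^D\theta^n(2N)^{1/p}.
\]
Fix $\kappa>1$ and $\vartheta\in(\kappa\theta,1)$. By Markov's inequality, the supremum exceeds $C(n+1)^D\theta^n\kappa^{n+1}$ with probability at most $2N\kappa^{-c_0N/(2D)}$. We sum over $n\le L$, and use \eqref{eq:G} for $n=0$.
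\end{proof}

We now define the stationary processes
\[
Y^z=\sum_{n\le L}z^nY^{[n]},\qquad y^z=\sum_{n\ge0}z^ny^{[n]},
\]
and fix $R=2+C/(1-\vartheta)$. By the free version of Lemma \ref{lem:wick}, $y_0^z$ is a planar solution of $zW$. It has norm at most $R-2$, and so does $Y^z$, w.o.p.\ on any fixed time interval. The process $y^z$ solves the free analogue of
\begin{equation}\label{eq:langevin}
X_t=G_t+e^{-t}(X_0-G_0)+z\int_0^te^{-(t-s)}\D W(X_s)\,ds .
\end{equation}
On a fixed interval, $Y^z$ solves \eqref{eq:langevin} up to an error of norm $\sum_{n\ge L}C(n+1)^D\vartheta^n\le e^{-cN}$, w.o.p.

\begin{lemma}\label{lem:strong}
Let $T,\epsilon>0$. There is a piecewise linear path $(p_t)_{t\le T}$ of polynomials in the values of the driving process at finitely many times, such that $\sup_t\|y_t^z-p_t(\g)\|\le\epsilon$ and, w.o.p., $\sup_t\|Y_t^z-p_t(G)\|\le\epsilon$. Moreover, for every polynomial $Q$, w.o.p.
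\[
\big|\|Q(Y_0^z)\|-\|Q(y_0^z)\|\big|+\big|\tr Q(Y_0^z)-\tau(Q(y_0^z))\big|\le\epsilon .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:norm} we may keep only boundedly many orders. By \eqref{eq:G} we may then truncate each time integral and replace it by a Riemann sum. The second claim follows from Theorem \ref{thm:male} and Gaussian concentration, because norms and normalized traces of polynomials are Lipschitz for $|\cdot|$ on operator norm balls. Uniformity in $z$ holds because $Y^z$ and $y^z$ are Lipschitz in $z$ by Lemma \ref{lem:norm}.
\end{proof}

\subsection{Linear stability}
For tuples $X,X'$, define an operator on $\mathrm M_N(\C)^d$ by
\[
(H(X,X')\Delta)_i=\sum_{a,j,b}c_{X_iaX_jb}\,a(X)\Delta_j\,b(X'),
\]
so that $\D W(X)-\D W(X')=H(X,X')(X-X')$. We measure such operators by their norm for $|\cdot|$. On operator norm balls, $H$ is then bounded, and Lipschitz with respect to $\|\cdot\|$, uniformly in $N$. Let $J^z_t$ solve
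\[
\partial_tJ_t^z=\big(zH(Y_t^z,Y_t^z)-1\big)J_t^z,\qquad J_0^z=1.
\]
Without convexity this flow may expand at short times. We show that it contracts at long times.

\begin{proposition}\label{prop:linear}
There is $T_1>0$ such that $\|J_{T_1}^z\|\le1/4$ w.o.p.
\end{proposition}

\begin{proof}
Fix $T$ and write $J_T^z=\sum_nz^nJ^{[n]}$. We claim that there are $\sigma>0$, $\theta_1<1$ and $C$, independent of $T$, such that for each fixed $n$,
\begin{equation}\label{eq:Jn}
\|J^{[n]}\|\le C\theta_1^ne^{-\sigma T}\qquad\text{w.o.p.}
\end{equation}
This suffices. By Lemma \ref{lem:norm}, w.o.p.\ $\|J_T^z\|\le e^{CT}$ for all complex $|z|\le\vartheta^{-1/2}$, so $\|J^{[n]}\|\le e^{CT}\vartheta^{n/2}$ for all $n$. We choose $T$ so that the bounds \eqref{eq:Jn} sum to at most $1/8$, and then $n_0$ so that $\sum_{n>n_0}e^{CT}\vartheta^{n/2}\le1/8$.

For $n\le L$, the tuple $J^{[n]}\Delta$ is a sum over trees with $n$ inner vertices, root time $T$ and one distinguished leaf. This leaf carries $e^{-s}1_{s>0}\Delta_j$, where $s$ is the time of its parent. We regard $J^{[n]}$ as a real operator on $\mathcal H_N$ and compute the trace of $(J^{[n]*}J^{[n]})^p$ in an orthonormal basis $(E_\alpha)$. The tensor $\sum E_\alpha\otimes E_\alpha$ is $N$ times the covariance of $\gamma_N$. Hence this trace joins $2p$ trees in a ring, alternately at their roots and at their distinguished leaves, by ribbon edges of weight one.

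Place an outer vertex of degree two at each junction and apply Wick's formula. We obtain a rooted map $M$ with $2pn$ inner vertices, outer degree $4p$ and at most $pnD+2p$ edges. The edges that do not come from the pairing form a connected spanning subgraph with one cycle. Their number equals the number of vertices, so the power of $N$ is $N^{2-2g}$.

Fix $M$, and fix which of its outer vertices are root junctions; there are at most $2^{2p}$ choices. Split each of the other junctions into two vertices of degree one, called tips. If the parent of a tip has time $T-u$, then the factor carried by the tip is
\[
e^{-(T-u)}1_{u<T}=1_{u<T}\int_T^\infty e^{-(u'-u)}\,du'.
\]
So we again integrate the density \eqref{eq:fpp}, with distances measured from the root junctions. We integrate it only over configurations in which each of the $2p$ trees contains a tip at distance more than $T$. The trees have no edge in common, so the sum of the edge lengths $\omega_e$ exceeds $2pT$. The sum over forests and times is therefore at most
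\[
\P\Big(\sum_e\omega_e>2pT\Big)\le e^{-2p\sigma T}(1-\sigma)^{-pnD-2p}.
\]
Choose $\sigma$ with $\theta_1=\theta(1-\sigma)^{-D/2}<1$. By \eqref{eq:sumg}, for $p=\lfloor c_0N/(2n+4)\rfloor$,
\[
\E\|J^{[n]}\|^{2p}\le2N^2\big(C\theta_1^ne^{-\sigma T}\big)^{2p}.
\]
Markov's inequality gives \eqref{eq:Jn}.
\end{proof}

\subsection{Contraction inside a cut-off}
Fix a real function $\phi\in C_c^\infty(\R)$ equal to the identity on $[-R,R]$, and put
\[
V_z(X)=\tfrac12|X|^2-z\Tr W(\phi(X_1),\dots,\phi(X_d)).
\]
Writing $\phi$ as a Fourier integral and using Duhamel's formula shows that
\begin{equation}\label{eq:V}
\|\nabla^2V_z\|\le\Lambda,\qquad|\nabla V_z(X)-X|\le C\sqrt N,
\end{equation}
with constants independent of $N$. From now on, $X_t$ denotes a solution of $dX=-\nabla V_z\,dt+\sqrt{2/N}\,dB$, with the same Brownian motion as $G$. It satisfies \eqref{eq:langevin} as long as $\|X_t\|<R$.

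\begin{proposition}\label{prop:contract}
Let $z_0\in[0,1]$. There are $C_1,c_1>0$ with the following property. For every $T$ there are a cut-off $P$ for $y_0^{z_0}$ and a neighborhood $I$ of $z_0$ in $[0,1]$ such that, for large $N$,
\[
\big(\E|X_T-X_T'|^2\big)^{1/2}\le C_1e^{-c_1T}|X_0-X_0'|\qquad(z\in I,\ X_0,X_0'\in\Omega_P^N).
\]
\end{proposition}

\begin{proof}
While both solutions have norm less than $R$, their difference solves the linear equation $\dot\Delta=(zH(X,X')-1)\Delta$. By Proposition \ref{prop:linear}, stationarity and Gronwall's lemma, there is $\eta\in(0,1)$ such that the following holds w.o.p.\ on any given interval of length $T_1$: if both solutions stay within $\eta$ of $Y^z$ in operator norm, then $|\Delta|$ is at least halved. We show that solutions started in a fine cut-off come this close to $Y^z$.

\step{1} We begin with the free equation at $z=z_0$. Let $\g'$ be a free copy of $\g$, and put
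\[
\hat\g_t=\g'_t\quad(t\le0),\qquad\hat\g_t=\g_t+e^{-t}(\g_0'-\g_0)\quad(t\ge0).
\]
This process has the same covariance as $\g$. Let $\hat y$ be built from $\hat\g$ as $y=y^{z_0}$ is from $\g$. Then $x'=\hat y_0$ is a copy of $y_0$ that is free from $\g$, and $\hat y$ solves the free version of \eqref{eq:langevin} driven by $\g$ and started at $x'$. By local existence and uniqueness, $\hat y_t$ lies in $C^*(1,x',\g)$ for $t\ge0$.

Since $\hat\g_t-\g_t\to0$, induction gives $\hat y_t^{[n]}-y_t^{[n]}\to0$ for each $n$ as $t\to\infty$. By Lemma \ref{lem:norm}, there is $T_0$ such that $\|\hat y_t-y_t\|\le\eta/2$ for $t\ge T_0$.

\step{2} Let $T>T_0$ and $\delta>0$. We claim that there are $P$ and $I$ such that, for large $N$, $z\in I$ and $X_0\in\Omega_P^N$,
\begin{equation}\label{eq:forget}
\P\Big(\sup_{T_0\le t\le T}\|X_t-Y_t^z\|>\eta\Big)\le\delta .
\end{equation}
Suppose not. By \eqref{eq:cutoff}, we find counterexamples with $N\to\infty$, $z\to z_0$ and $\limsup\|Q(X_0)\|\le\|Q(x')\|$ for all $Q$. Every limit point of $Q\mapsto\tr Q(X_0)$ is then a tracial state on $C^*(1,x')$. By Proposition \ref{prop:planar} it equals $\tau$, so $X_0\to x'$ strongly. Lemma \ref{lem:strong} lets us complete this sequence to all dimensions. By Theorem \ref{thm:male}, $X_0$ and any finitely many $G_s$ converge jointly and strongly to $x'$ and the corresponding $\g_s$.

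Approximate $\hat y$ uniformly on $[0,T]$ by a piecewise linear path $\hat p_t(x',\g)$ of polynomials in finitely many variables. This path solves the free equation up to an arbitrarily small error. Now use strong convergence, \eqref{eq:G} and Lemma \ref{lem:strong}. With probability tending to one, the path $\hat p_t(X_0,G)$ solves \eqref{eq:langevin} with initial value $X_0$ up to an arbitrarily small error, has norm at most $R-1$, and is within $3\eta/4$ of $Y_t^z$ on $[T_0,T]$. By Gronwall's lemma in operator norm, $X_t$ stays within $\eta/4$ of this path. This contradicts the choice of the counterexamples.

\step{3} Outside an event of probability at most $3\delta$, we obtain
\[
|\Delta_T|\le e^{\Lambda(T_0+T_1)}\,2^{-\lfloor(T-T_0)/T_1\rfloor}\,|\Delta_0| .
\]
The bound $|\Delta_T|\le e^{\Lambda T}|\Delta_0|$ always holds, and it covers the case $T\le T_0$. It remains to take $\delta$ small in terms of $T$.
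\end{proof}

\section{The genus expansion and its converse}\label{sec:main}

\subsection{Subcritical potentials}
We keep the setting of Section \ref{sec:dyn}. Proposition \ref{prop:contract} cannot simply be iterated, because the dynamics need not preserve $\Omega_P^N$. We use instead that the restricted Gibbs measure minimizes relative entropy on this set.

\begin{proposition}\label{prop:couple}
Let $z_0\in[0,1]$ and let $P$ be a sufficiently fine cut-off for $y_0^{z_0}$. Uniformly for $z$ near $z_0$, a sample $X$ of $\mu_N^{zW,P}$ can be coupled with $Y_0^z$ so that $|X-Y_0^z|\le e^{-cN}$ w.o.p.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:flow} to $V_z$. Choose $T$ such that $\kappa=C_1e^{-c_1T}$ satisfies $\kappa(1+\sqrt{TC_\Lambda})\le1/2$. Let $P$ force $\|X\|<R$ and be finer than the cut-off of Proposition \ref{prop:contract}. Restrict $z$ so that $\|P(y_0^z)\|$ stays bounded away from $1$.

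Write $\Omega=\Omega_P^N$ and $\mu=\mu_N^{zW,P}$. Then $\mu$ is $\pi$ conditioned on $\Omega$, so $N\F(\mu)=-\log\pi(\Omega)$. Let $\nu$ be the law of $Y_0^z$ conditioned to lie in $\Omega$. This event holds w.o.p., with a margin, by Lemma \ref{lem:strong}.

The tuple $Y_0^z$ is independent of the noise after time $0$. By Gronwall's lemma, the solution started at $Y_0^z$ stays within $e^{-cN}$ of $Y_t^z$ on $[0,T+1]$, w.o.p. The process $Y^z$ is stationary, and $\nu$ and $S_T\nu$ have fourth moments $O(N^2)$ by \eqref{eq:V}. Hence
\begin{equation}\label{eq:stat}
\Was(S_T\nu,\nu)\le e^{-cN},\qquad\epsilon:=S_{T+1}\nu(\Omega^c)\le e^{-cN}.
\end{equation}
Comparing relative entropies on the partition $\{\Omega,\Omega^c\}$ gives
\[
N\F(S_{T+1}\nu)\ge(1-\epsilon)N\F(\mu)+\epsilon\log\epsilon+(1-\epsilon)\log(1-\epsilon).
\]
The second moment of $\pi$ is $O(N)$ by \eqref{eq:V} and integration by parts. So \eqref{eq:reg} with $\alpha=\pi$ gives $\F(S_{T+1}\nu)\le CN$, and we conclude that $\F(\mu)\le\F(S_{T+1}\nu)+e^{-cN}$.

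Put $w=\Was(\mu,\nu)$. Both measures are supported in $\Omega$, so $\Was(S_T\mu,S_T\nu)\le\kappa w$. By \eqref{eq:diss} and \eqref{eq:reg},
\[
\frac1T\Was(\mu,S_T\mu)^2\le\F(S_{T+1}\nu)-\F(S_T\mu)+e^{-cN}\le C_\Lambda\kappa^2w^2+e^{-cN}.
\]
On the other hand, \eqref{eq:stat} and the triangle inequality give $\Was(\mu,S_T\mu)\ge(1-\kappa)w-e^{-cN}$. The choice of $T$ now forces $w\le e^{-cN}$.
\end{proof}

We write $C_r$ for the joint cumulant of order $r$.

\begin{theorem}[Genus expansion]\label{thm:main}
Let $W$ be subcritical, let $x$ be its planar solution, and let $P$ be a sufficiently fine cut-off for $x$. There are $C$ and $N_0$ such that the following hold for $N\ge N_0$.
\begin{enumerate}
\item For every $m\ge0$,
\[
\Big|\frac1{N^2}\log Z_N(W,P)-\sum_{g<m}\frac{F_g(W)}{N^{2g}}\Big|\le\frac{C^{m+1}(2m)!}{N^{2m}} .
\]
\item For non-empty words $q_1,\dots,q_r$ there is $C'$ such that, under $\mu_N^{W,P}$ and for every $m\ge0$,
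\[
\Big|N^{r-2}C_r(\Tr q_1,\dots,\Tr q_r)-\sum_{g<m}\frac{\M_g^W(q_1,\dots,q_r)}{N^{2g}}\Big|\le\frac{(C')^{m+1}(2m)!}{N^{2m}} .
\]
\end{enumerate}
Moreover, samples of $\mu_N^{W,P}$ almost surely converge strongly to $x$, and any two sufficiently fine cut-offs satisfy $Z_N(W,P)/Z_N(W,P')=1+O(e^{-cN})$.
\end{theorem}

\begin{proof}
Strong convergence follows from Proposition \ref{prop:couple}, Lemma \ref{lem:strong} and the Borel--Cantelli lemma. If Proposition \ref{prop:couple} applies to $P$ and $P'$ at the same $z$, the same results give $\mu_N^{zW,P}(\Omega^N_{P'})\ge1-e^{-cN}$, and likewise with $P,P'$ exchanged. Thus
\begin{equation}\label{eq:ratio}
Z_N(zW,P)/Z_N(zW,P')=1+O(e^{-cN}).
\end{equation}

\step{1} We expand moments. Let $q_1,\dots,q_r$ have total length $\ell\le aN$. Let $\alpha_{h,n}$ be the total weight of the graphs in Lemma \ref{lem:wick} with $\chi=2r-2h$, and put $\alpha_h=\sum_nz^n\alpha_{h,n}$. We claim that, in the setting of Proposition \ref{prop:couple} and for all $m\ge0$,
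\begin{equation}\label{eq:moments}
\Big|\E\prod_{j=1}^r\tr q_j(X)-\sum_{h<m}\frac{\alpha_h}{N^{2h}}\Big|\le B_r\,C^{\ell+m}\frac{(2m)!}{N^{2m}},
\end{equation}
where only $B_r$ depends on $r$.

Such a graph has at most $r$ components, and their genera add up to at most $h$. Proposition \ref{prop:allgenus} gives
\begin{equation}\label{eq:alpha}
|\alpha_{h,n}|\le B_rC^{\ell+h}\vartheta^n(n+\ell)^{2h}.
\end{equation}
We take $a$ so small that $C(4a)^2\le1/2$.

Let $\Pi$ be the series $\prod_j\tr q_j(Y_0(z))$, truncated after order $L$ in $z$. By Lemma \ref{lem:norm} and Proposition \ref{prop:couple}, w.o.p.\ it differs from $\prod_j\tr q_j(X)$ by at most $C^\ell e^{-cN}$. The latter product is bounded by $R^\ell$. Also $\E|\Pi|^2\le B_rC^\ell$, by Lemma \ref{lem:wick} and \eqref{eq:alpha} applied to $|W|$. Hence
\[
\Big|\E\prod_j\tr q_j(X)-\sum_{n\le L}\sum_{h\ge0}\frac{z^n\alpha_{h,n}}{N^{2h}}\Big|\le B_rC^\ell e^{-cN}.
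\]
We must remove the terms with $n\le L$, $h\ge m$, and add those with $n>L$, $h<m$. For the former, the bounds \eqref{eq:alpha} divided by $N^{2h}$ decrease geometrically in $h$. For the latter we use $(n+\ell)/N\ge a$. Both contributions are at most
\[
B_rC^{\ell+m}N^{-2m}\sum_n\vartheta^n(n+\ell)^{2m}.
\]
Now $(n+\ell)^{2m}\le(2m)!\,\epsilon^{-2m}e^{\epsilon(n+\ell)}$ for every $\epsilon>0$, and $e^{-cN}\le(2m)!/(cN)^{2m}$. This proves \eqref{eq:moments}.

\step{2} A cumulant is a polynomial in moments. Expansions with remainders $C^{m+1}(2m)!N^{-2m}$ are stable under products, since $(2j)!(2m-2j)!\le(2m)!$. The moment--cumulant formula keeps exactly the connected graphs, for which $h=g+r-1$. As $(2m+2r-2)!\le B_rC^m(2m)!$, we obtain (2).

For (1), we use
\[
\partial_z\log Z_N(zW,P)=N^2\,\E\tr W(X),\qquad\partial_zF_g(zW)=\M_g^{zW}(W).
\]
By compactness, $[0,1]$ is a finite union of consecutive closed intervals, on each of which Proposition \ref{prop:couple} holds with a single cut-off. We integrate \eqref{eq:moments} with $r=1$ over each interval, and change the cut-off at the endpoints by \eqref{eq:ratio}. At $z=0$ the partition function is $1-O(e^{-cN})$.
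\end{proof}

\subsection{Sharpness of the threshold}

\begin{theorem}[Converse]\label{thm:converse}
Let $W$ have non-negative coefficients and a planar solution $x$. Suppose that, for some cut-off $P$ and along some sequence of dimensions, samples of $\mu_N^{W,P}$ converge strongly to $x$ in probability. Then $zW$ is subcritical for every $z\in[0,1)$.
\end{theorem}

\begin{proof}
We show that the planar solution is stable, deduce a bound for the operator $K$, and then bound annuli.

\step{1} Let $u$ be a self-adjoint polynomial, and let $\Theta_t$ be the flow of the vector field $\D u$. For small $|t|$ it is defined on a given operator norm ball of any $C^*$-algebra, as a uniform limit of polynomials. Choose $\epsilon$ with $\|P(x)\|<1-\epsilon$, and put $A_N=\{X:\|P(X)\|\le1-\epsilon\}$. Then $\Theta_tA_N\subset\Omega_P^N$ for small $|t|$, uniformly in $N$. Liouville's formula gives
\[
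1\ge\mu_N^{W,P}(\Theta_tA_N)=\int_{A_N}\exp\Big(N^2\int_0^t\mathcal L(\Theta_sX)\,ds\Big)\,d\mu_N^{W,P},
\]
where
\[
\mathcal L=\sum_i\Big((\tr\otimes\tr)\,\partial_i\D_iu+\tr(\D_iu\,\D_iW)\Big)-\tr\Num u .
\]
Letting $N\to\infty$, we get $\int_0^t\mathcal L(\Theta_sx)\,ds\le0$ for small $t$ of either sign, with $\tau$ in place of $\tr$. The second derivative at $t=0$ is therefore non-positive:
\begin{equation}\label{eq:second}
\sum_i\tau_W\big(\D_i(Ku-\Num u)\,\D_iu\big)\le0 .
\end{equation}

\step{2} Let $B_\ell$ be the compression of $K\Num^{-1}$ to the cyclic words of length at most $\ell$. It is a finite non-negative matrix that commutes with the involution. Let $\rho$ be its spectral radius. By the Perron--Frobenius theorem there is a self-adjoint $u\ne0$ with non-negative coefficients such that $B_\ell\Num u=\rho\Num u$. Then $Ku-\rho\Num u$ has non-negative coefficients. Since $\tau_W\ge0$ on words, \eqref{eq:second} gives
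\[
(\rho-1)\sum_i\tau_W(\D_i\Num u\,\D_iu)\le0 .
\]
The sum is positive because $\tau_W(ww^*)\ge1$ for every word $w$. Hence $\rho\le1$.

In a planar map $M$ with outer vertices $q_1,q_2$, peel a uniformly chosen half-edge of the first vertex, and repeat until the procedure stops. Let $p_\ell(M)$ be the probability that the degree of this vertex never exceeds $\ell$, where $\ell\ge|q_1|$. By the proof of \eqref{eq:tutte}, the runs with $j+1$ steps contribute
\[
\sum_i\tau_W\big(\D_i\Num^{-1}B_\ell^{\,j}q_1\cdot\D_iq_2\big)
\]
to $\sum_Mc(M)p_\ell(M)$. Each step removes an edge. Thus, for every $\epsilon>0$,
\begin{equation}\label{eq:peel}
\sum_{M\text{ with at most }e\text{ edges}}c(M)\,p_\ell(M)=O\big((1+\epsilon)^e\big)\qquad(e\to\infty).
\end{equation}

\step{3} Let $M$ be a chain of $2p$ annuli, each with $n$ vertices and $k$ legs, closed by two outer vertices. It has at most $e=pnD+k$ edges. We claim that $p_\ell(M)\ge(1-\epsilon)^{2e}$ for some $\ell$ that depends on $n,k,\epsilon$ but not on $p$.

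Give the half-edges independent exponential clocks of mean one. Start each clock when its vertex is absorbed, those of the first outer vertex starting at time $0$. Peel a half-edge when its clock rings, if it is still present. By lack of memory, this is the uniform procedure. Choose $\delta$ so that each clock lies in $[\delta,1/\delta]$ with probability at least $1-\epsilon$, and suppose that all clocks do.

Let $b(t)$ be the last annulus in which a vertex has been absorbed by time $t$, with $b(t)=0$ if there is none. The absorbed vertices form a connected set, so every earlier annulus also contains one. A neighbor of an absorbed vertex is absorbed or deleted within time $1/\delta$, and the neighbors of a deleted vertex are already absorbed or deleted. Each annulus is connected. So all half-edges of the first $b(t)$ annuli have disappeared by time $t+(n+1)/\delta$, unless the procedure has stopped. On the other hand, a vertex is absorbed at least $\delta$ later than the vertex that leads to it, so $b(t+s)-b(t)\le s/\delta+1$. The degree therefore never exceeds
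\[
\ell=k+nD\big((n+1)/\delta^2+1\big),
\]
which proves the claim.

By \eqref{eq:peel}, the closed chains have total weight $O(\beta^{2pn})$ for every $\beta>1$. Lemma \ref{lem:chain} then bounds the weight of the rooted annuli with $n$ vertices and $k$ legs by $C_\delta^k(1+\delta)^n$, for every $\delta>0$. The discs with a given boundary word of length $k$ have total weight at most $\|x\|^k$, since they contribute to a moment of $x$. So condition (b) of Proposition \ref{prop:allgenus} holds for $zW$ whenever $z<1$.
\end{proof}

For a potential with non-negative coefficients, apply the two theorems to $zW$. They show that strong convergence to the planar solution holds, for suitable cut-offs, when $z<\min(\rho_0,\rho_1)$. It holds for no cut-off when $z>\min(\rho_0,\rho_1)$.

\begin{remark}[The torus condition cannot be dropped]
Let $W=\frac14\sum_{j=2}^d(X_1X_jX_1X_j+X_jX_1X_jX_1)$. Its maps consist of simple closed curves of color $1$ that cross simple closed curves of the other colors. On the sphere each curve has at least two crossings. The planar maps with $n$ vertices thus have weight at most $C^nd^{n/2}$, and $\rho_0\ge c/\sqrt d$. On the torus, one curve of color $1$ can cross $n$ parallel curves once each, so $\rho_1\le1/(d-1)$. For large $d$ and $\rho_1<z<\rho_0$, the planar solution exists by Proposition \ref{prop:planar}, but no restricted Gibbs measure converges strongly to it.
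\end{remark}

\section{Applications of the genus expansion}\label{sec:app}

In the first two subsections, $X$ has law $\mu_N^{W,P}$, with $W$ and $P$ as in Theorem \ref{thm:main}. We fix self-adjoint polynomials $Q_1,\dots,Q_r$ and a number $R_0$ with $\|Q_j\|\le R_0$ on all the sets $\Omega_P^N$.

\subsection{Smooth multi-trace statistics}
Moments under $\mu_N^{W,P}$ are not known to be rational in $1/N$. The bound \eqref{eq:moments} replaces this property and lets us apply the argument of \cite{CGV,CN}.

\begin{theorem}[Smooth expansion]\label{thm:smooth}
There are $r$-linear functionals $\nu_g$ such that, for every $m\ge1$, all $h_1,\dots,h_r\in C^{4m+1}([-R_0,R_0])$ and $N\ge N_0$,
\[
\Big|\E\prod_{j=1}^r\tr h_j(Q_j(X))-\sum_{g<m}\frac{\nu_g(h_1,\dots,h_r)}{N^{2g}}\Big|\le\frac{C(m)}{N^{2m}}\prod_{j=1}^r\|h_j\|_{C^{4m+1}} .
\]
The functionals $\nu_g$ with $g<m$ are continuous for the same norms.
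\end{theorem}

\begin{proof}
First let $h_j=T_{k_j}(\cdot/R_0)$ be Chebyshev polynomials, and put $k=m+\sum_jk_j$. The expectation $\Phi(N)$ satisfies $|\Phi(N)|\le1$. It is a linear combination of moments of total length at most $Ck$, with coefficients of total size at most $C^k$. Let $\nu_g$ be the corresponding combination of the $\alpha_g$. Applying \eqref{eq:moments} at order $k$, we find a constant $A\ge24$ such that $f(u)=\sum_{g<k}\nu_gu^{2g}$ satisfies
\[
|\Phi(N)-f(1/N)|\le(Ak/N)^{2k}\qquad(N\ge Ak).
\]
Lemma \ref{lem:interp} and Taylor's formula give $|\nu_g|\le C(m)k^{4g}$ for $g<m$, and
\[
\Big|\Phi(N)-\sum_{g<m}\nu_gN^{-2g}\Big|\le C(m)\,k^{4m}N^{-2m}
\]
for $N\ge4Ak$. For smaller $N$ the last inequality holds term by term, because $k^2/N\ge1/(4A)$.

The Chebyshev coefficients $b_l$ of a function $h$ satisfy $\sum_l(1+l)^{4m}|b_l|\le C(m)\|h\|_{C^{4m+1}}$, by the Cauchy--Schwarz inequality and Parseval's identity. We conclude by summing over $k_1,\dots,k_r$.
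\end{proof}

\subsection{Cumulants and the Central Limit Theorem}

\begin{theorem}
For $h_1,\dots,h_r\in C^{4r+1}([-R_0,R_0])$, the quantity
\[
N^{r-2}\,C_r\big(\Tr h_1(Q_1(X)),\dots,\Tr h_r(Q_r(X))\big)
\]
has a finite limit. For real $h_j\in C^\infty$, the variables $\Tr h_j(Q_j(X))-\E\Tr h_j(Q_j(X))$ converge jointly in distribution to a centered Gaussian vector.
\end{theorem}

\begin{proof}
Insert Theorem \ref{thm:smooth} with $m=r$ in the moment--cumulant formula for normalized traces. The coefficients of $N^{-2g}$ are continuous multilinear functionals of the $h_j$. For $g<r-1$ they vanish on polynomials by Theorem \ref{thm:main}(2), and hence everywhere. This proves the first claim. Applied to every order, it shows that the covariances converge and that all higher cumulants tend to zero.
\end{proof}

\subsection{Spin systems and smooth regularization}
For many models the torus condition follows from the planar one.

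\begin{proposition}
Suppose that for each color there is a disc of non-zero weight whose only leg has that color. Then $\rho_1\ge\rho_0$.
\end{proposition}

\begin{proof}
By scaling, it is enough to show that $W$ is subcritical when the rooted spheres with $n$ vertices have absolute weight $O(\beta^n)$ for some $\beta<1$. Cap each leg of a rooted piece with a fixed disc of the right color. A piece with $n$ vertices and $k$ legs becomes a rooted sphere with $n'$ vertices, where $n\le n'\le n+Ck$, and its weight changes by a factor between $C^{-k}$ and $C^k$. The piece is recovered by marking $k$ edges, which can be done in at most $(1+\epsilon)^{Dn'}\epsilon^{-k}$ ways. For small $\epsilon$ this gives condition (b) of Proposition \ref{prop:allgenus}.
\end{proof}

For example, the potential
\[
W=\sum_{i=1}^d\frac{t_i}3X_i^3+\frac\beta2\sum_{i\ne j}X_iX_j,\qquad t_i>0,\ \beta\ge0,
\]
describes the ferromagnetic $d$-state Potts model on trivalent maps in an external field, and the Ising model when $d=2$. A trivalent vertex with a loop is a disc with one leg. All the results above therefore hold at every interior point of the domain of convergence of the planar series.

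\begin{remark}[Smooth regularization]
The sharp cut-off can be replaced by a smooth weight. Take a sufficiently fine self-adjoint cut-off $P$, as in \eqref{eq:cutoff}. Let $\varphi$ be smooth with $0\le\varphi\le1$, supported in $[-1,1]$, and equal to $1$ on $[-b,b]$ for some $b>\|P(x)\|$. Then
\[
1_{\Omega^N_{P/b}}(X)\le\det\varphi(P(X))\le1_{\Omega^N_P}(X).
\]
By \eqref{eq:ratio}, the integral $\int e^{N\Tr W}\det\varphi(P)\,d\gamma_N$ equals $Z_N(W,P)(1+O(e^{-cN}))$, and the two Gibbs measures are exponentially close in total variation. This convergent integral with a smooth integrand thus has all the expansions proved above.
\end{remark}

\begin{thebibliography}{GMS22}

\bibitem[AGS08]{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Second edition, Birkh\"auser, 2008.

\bibitem[Avi82]{Av} D.~Avitzour. Free products of $C^*$-algebras. \emph{Trans. Amer. Math. Soc.} 271:423--435, 1982.

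\bibitem[BCG26]{BCG} D.~Benedetti, I.~Chevyrev and R.~Gurau. From path integral quantization to stochastic quantization: a pedestrian's journey. arXiv:2603.10761.

\bibitem[BS01]{BS} P.~Biane and R.~Speicher. Free diffusions, free entropy and free Fisher information. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37:581--606, 2001.

\bibitem[BG13]{BG} G.~Borot and A.~Guionnet. Asymptotic expansion of $\beta$ matrix models in the one-cut regime. \emph{Comm. Math. Phys.} 317:447--483, 2013.

\bibitem[Bo\.z91]{Boz} M.~Bo\.zejko. A $q$-deformed probability, Nelson's inequality and central limit theorems. In \emph{Nonlinear fields: classical, random, semiclassical}, 312--335. World Scientific, 1991.

\bibitem[BIPZ78]{BIPZ} E.~Br\'ezin, C.~Itzykson, G.~Parisi and J.-B.~Zuber. Planar diagrams. \emph{Comm. Math. Phys.} 59:35--51, 1978.

\bibitem[CGTV24]{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~A.~Tropp and R.~van Handel. A new approach to strong convergence. arXiv:2405.16026.

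\bibitem[CGV24]{CGV} C.-F.~Chen, J.~Garza-Vargas and R.~van Handel. A new approach to strong convergence II. The classical ensembles. Preprint, 2024.

\bibitem[CN26]{CN} B.~Collins and M.~Nagatsu. Smooth multi-trace statistics of classical ensembles: large $N$ expansions, cumulants, and matrix integrals. arXiv:2602.04614.

\bibitem[DV95]{DV} H.~N.~Djidjev and S.~M.~Venkatesan. Planarization of graphs embedded on surfaces. In \emph{Graph-Theoretic Concepts in Computer Science}, Lecture Notes in Comput. Sci. 1017, 62--72. Springer, 1995.

\bibitem[EM03]{EM} N.~M.~Ercolani and K.~D.~T.-R.~McLaughlin. Asymptotics of the partition function for random matrices via Riemann--Hilbert techniques and applications to graphical enumeration. \emph{Int. Math. Res. Not.} 2003(14):755--820.

\bibitem[Eyn06]{Eyn} B.~Eynard. Formal matrix integrals and combinatorics of maps. arXiv:math-ph/0611087.

\bibitem[GMS06]{GMS06} A.~Guionnet and E.~Maurel-Segala. Combinatorial aspects of matrix models. \emph{ALEA} 1:241--279, 2006.

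\bibitem[GMS07]{GMS07} A.~Guionnet and E.~Maurel-Segala. Second order asymptotics for matrix models. \emph{Ann. Probab.} 35:2160--2212, 2007.

\bibitem[GMS22]{GMS22} A.~Guionnet and E.~Maurel-Segala. Matrix models at low temperature. Preprint, 2022.

\bibitem[GS09]{GS09} A.~Guionnet and D.~Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18:1875--1916, 2009.

\bibitem[GS14]{GS14} A.~Guionnet and D.~Shlyakhtenko. Free monotone transport. \emph{Invent. Math.} 197:613--661, 2014.

\bibitem[HT05]{HT} U.~Haagerup and S.~Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162:711--775, 2005.

\bibitem[HZ86]{HZ} J.~Harer and D.~Zagier. The Euler characteristic of the moduli space of curves. \emph{Invent. Math.} 85:457--485, 1986.

\bibitem[JNP26]{JNP} D.~Jekel, E.~A.~Nikitopoulos and F.~Parraud. Asymptotic expansion for transport maps between laws of multimatrix models. arXiv:2604.03213.

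\bibitem[JR94]{JR} A.~Jevicki and J.~P.~Rodrigues. Loop space Hamiltonians and field theory of non-critical strings. \emph{Nuclear Phys. B} 421:278--292, 1994.

\bibitem[KS91]{KS} D.~Kutasov and N.~Seiberg. Number of degrees of freedom, density of states and tachyons in string theory and CFT. \emph{Nuclear Phys. B} 358:600--618, 1991.

\bibitem[LT80]{LT} R.~J.~Lipton and R.~E.~Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9:615--627, 1980.

\bibitem[Mal12]{Male} C.~Male. The norm of polynomials in large random and deterministic matrices. \emph{Probab. Theory Related Fields} 154:477--532, 2012.

\bibitem[MS06]{MS} E.~Maurel-Segala. High order expansion of matrix models and enumeration of maps. Preprint, 2006.

\bibitem[PW81]{PW} G.~Parisi and Y.-S.~Wu. Perturbation theory without gauge fixing. \emph{Sci. Sinica} 24:483--496, 1981.

\bibitem[PS23]{PS} F.~Parraud and K.~Schnelli. The free energy of matrix models. arXiv:2310.12948.

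\bibitem[tH74]{tH} G.~'t~Hooft. A planar diagram theory for strong interactions. \emph{Nuclear Phys. B} 72:461--473, 1974.

\end{thebibliography}

\end{document}
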